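\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}

\title[Decaying skew-shift potentials]{Schr\"odinger operators with decaying skew-shift potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Decaying potential, skew-shift, Pr\"ufer variables, localization}
\subjclass[2020]{47B36, 81Q10}

\begin{document}

\begin{abstract}
We study half-line discrete Schr\"odinger operators with potentials $f_nW_n$, where $f_n$ decreases to zero and the sums and autocorrelations of $W$ have square-root cancellation. Examples are $W_n=\cos(2\pi\omega n^2)$ with $\omega$ badly approximable, almost every polynomial phase of degree at least two, and the Rudin--Shapiro sequence.

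We show that these deterministic operators have the phase diagram known for independent random $W_n$. The absolutely continuous spectrum is empty if and only if $f\notin\ell^2$. For almost every boundary condition, the spectrum is pure point if $f_n=\lambda n^{-\gamma}$ with $0<\gamma<1/2$ or if $f$ decays logarithmically, and for $\gamma=1/2$ it changes from singular continuous to pure point at explicit energies. For the skew-shift at small constant coupling, we prove the conjectured asymptotics of the Lyapunov exponent in an averaged sense.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is the family of discrete Schr\"odinger operators
\begin{equation}\label{1.1}
(H_tu)_n=u_{n+1}+u_{n-1}+(V_n+t\delta_{n,1})u_n,\qquad u_0=0,
\end{equation}
on $\ell^2(\{1,2,\dots\})$, where $t\in\mathbb R$ parametrizes the boundary condition. Background can be found in \cite{KLS,PF}. The vector $\delta_1$ is cyclic, and we denote its spectral measure by $\mu_t$. By a \emph{solution} at energy $E$ we mean a sequence $\{\psi_n\}_{n\ge1}$ with
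\begin{equation}\label{1.2}
\psi_{n+1}+\psi_{n-1}+V_n\psi_n=E\psi_n,\qquad n\ge2 .
\end{equation}

We take $V_n=f_nW_n$, where $W$ is bounded and the \emph{envelope} $f$ is positive and nonincreasing. If $f_n\to0$, the essential spectrum is $[-2,2]$. The spectral type is well understood when the $W_n$ are independent random variables. The problem we address is whether a deterministic sequence such as $\cos(2\pi\omega n^2)$ leads to the same answer. We isolate the following property of $W$.

\begin{defn}\label{D1.1}
A sequence $\{W_n\}_{n\ge1}$ of real random variables on a probability space $\Omega$ has \emph{square-root cancellation} with variance $\sigma^2>0$ if there is $A<\infty$ such that $|W_n|\le A$ and, for all finite intervals $I$ of positive integers and all integers $P\ge1$,
\begin{gather}
\E\Bigl|\sum_{n\in I}W_n\Bigr|^4\le A|I|^2,\qquad
\E\Bigl|\sum_{n\in I}(W_n^2-\sigma^2)\Bigr|^2\le A|I|,\label{1.3}\\
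\sum_{h=1}^P\E\Bigl|\sum_{n:\ n,\,n+h\in I}W_nW_{n+h}\Bigr|^2\le AP|I|.\label{1.4}
\end{gather}
\end{defn}

The main case is that of a single deterministic sequence. Then $\Omega$ is one point, and both $\E$ and the words ``almost surely'' can be deleted. Lemma~\ref{L2.1} verifies the definition in the following cases.
\begin{enumerate}[\rm (a)]
\item $W_n=\cos2\pi(\omega n^2+\phi n+\delta)$, where $\phi,\delta$ are arbitrary and $\omega$ is badly approximable, for instance a quadratic irrational.
\item The Rudin--Shapiro sequence $W_n=\pm1$.
\item $W_n=\cos2\pi(\omega s_n+\phi n+\delta_n)$, where $(\omega,\phi)$ is uniform in $[0,1]^2$, the $\delta_n$ are arbitrary, and $s_n$ is a strictly increasing, strictly convex sequence of integers. This covers almost every polynomial phase of any degree $d\ge2$.
\item Uniformly bounded $4$-wise independent variables with mean $0$ and variance $\sigma^2$.
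\end{enumerate}
In (a) and (c), $\sigma^2=1/2$.

In the next three theorems, $W$ is any sequence with square-root cancellation.

\begin{thm}[The $\ell^2$ dichotomy]\label{T1.1}
Let $f_n\to0$. If $f\notin\ell^2$, then almost surely $\sigma_{\rm ac}(H_t)=\emptyset$ for all $t$.
\end{thm}

If $f\in\ell^2$, then $\sigma_{\rm ac}(H_t)=[-2,2]$ by Deift--Killip \cite{DK}, so the condition is necessary and sufficient.

\begin{thm}[Slow decay]\label{T1.2}
Let $f_n\to0$ and $n_j=\min\{n: f_n\le2^{-j}\}$. Assume that
\begin{equation}\label{1.5}
n_{j+1}\ge2n_j\ \text{ for large }j,\qquad \frac{4^{-j}n_j}{\log n_{2j}}\to\infty .
\end{equation}
Then almost surely, for Lebesgue almost every $t$:
\begin{enumerate}[\rm (i)]
\item $H_t$ has pure point spectrum, and its eigenfunctions with eigenvalues in $(-2,2)$ decay faster than any power of $n$;
\item if $f_n=\lambda n^{-\gamma}$ with $0<\gamma<1/2$, these eigenfunctions obey $u_n^2+u_{n+1}^2=\exp(-n^{1-2\gamma+o(1)})$.
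\end{enumerate}
\end{thm}

\begin{thm}[Critical decay]\label{T1.3}
Let $f_n=\lambda n^{-1/2}$, and set $\beta(E)=\lambda^2\sigma^2/(4-E^2)$ for $|E|<2$. Then almost surely:
\begin{enumerate}[\rm (i)]
\item for a.e.\ $E\in(-2,2)$ there is a solution with $\psi_n^2+\psi_{n+1}^2=n^{-\beta(E)+o(1)}$, and for real solutions independent of it this quantity is $n^{\beta(E)+o(1)}$;
\item for a.e.\ $t$, the measure $\mu_t$ is pure point on $\{\beta>1\}$ and purely singular continuous on $\{\beta<1\}$, and for $\mu_t$-a.e.\ $E$ in the latter set
\[
\liminf_{\epsilon\downarrow0}\frac{\log\mu_t((E-\epsilon,E+\epsilon))}{\log\epsilon}=1-\beta(E).
\]
\end{enumerate}
\end{thm}

\begin{remark}
Condition \eqref{1.5} holds for $\lambda n^{-\gamma}$ with $\lambda>0$ and $0<\gamma<1/2$. It also holds if, for large $n$, $f_n$ is a negative power of $\log n$ or of an iterated logarithm.
\end{remark}

\begin{remark}
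The pure point statements cannot hold for every $t$, by del Rio--Makarov--Simon \cite{DMS} and Gordon \cite{Gor}.
\end{remark}

For the quadratic phase, the theorems give the following picture.

\begin{cor}\label{C1.4}
Let $\omega$ be badly approximable, $\lambda,\gamma>0$, and
\[
V_n=\lambda n^{-\gamma}\cos(2\pi\omega n^2).
\]
Then $\sigma_{\rm ac}(H_t)=\emptyset$ if and only if $\gamma\le1/2$. For a.e.\ $t$, the spectrum is pure point if $\gamma<1/2$. If $\gamma=1/2$, then for a.e.\ $t$ it is purely singular continuous where $E^2<4-\lambda^2/2$ and pure point elsewhere.
\end{cor}

The method also applies to a constant envelope $f_n\equiv\lambda$. Put
\begin{equation}\label{1.6}
\Gamma(E)=\frac{\sigma^2}{2(4-E^2)} .
\end{equation}

\begin{thm}[Constant coupling]\label{T1.5}
Let $W$ be stationary and ergodic with square-root cancellation, and let $L_\lambda(E)$ be the Lyapunov exponent of the potential $\lambda W$. Let $K\subset(-2,2)$ be a compact interval of positive length.
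\begin{enumerate}[\rm (i)]
\item As $\lambda\downarrow0$, $\lambda^{-2}L_\lambda\to\Gamma$ weakly in $L^{4/3}(K)$.
\item There is $c>0$ such that $|\{E\in K: L_\lambda(E)\ge\frac12\lambda^2\Gamma(E)\}|\ge c$ for all small $\lambda>0$.
\item If $\lambda_j=2^{-j}\lambda_0$ with $0<\lambda_0\le1$, then $\frac1J\sum_{j=1}^J\lambda_j^{-2}L_{\lambda_j}(E)\to\Gamma(E)$ for a.e.\ $E\in(-2,2)$.
\end{enumerate}
\end{thm}

This covers $W_n=\cos 2\pi(S^nx)_1$ for the skew-shift
\[
S(x_1,\dots,x_d)=(x_1+x_2,\dots,x_{d-1}+x_d,x_d+\omega)
\]
on $(\mathbb R/\mathbb Z)^d$. For $d=2$ we need $\omega$ badly approximable and use (a). For $d\ge3$ every irrational $\omega$ is allowed, by (c) with $s_n=\binom n2$. It is conjectured that $L_\lambda(E)>0$ for all $\lambda>0$ and all $E$ \cite[Ch.~15]{Bou2}. We do not prove that conjecture, and we do not show that the energies in (ii) lie in the spectrum.

For independent $W_n$, dense point spectrum with a decaying envelope was found by Simon \cite{Sim1}. The transition at $\gamma=1/2$ is due to Delyon--Simon--Souillard \cite{DSS}, Kotani--Ushiroya \cite{KU} in the continuum, and Kiselev--Last--Simon \cite{KLS}. The constants in Theorem~\ref{T1.3} agree with \cite{KLS}, and $\lambda^2\Gamma$ is the weak coupling formula of \cite{PF}. These proofs rely on independence or mixing. The deterministic decaying examples known to us are built for the purpose. They include the sparse potentials of Pearson \cite{Pea} and the embedded eigenvalues of Naboko \cite{Nab}. Decaying coefficients with cubic phases also arise from Stark operators, in the work of Perelman \cite{Per} and Frank--Larson \cite{FL}. As far as we know, even the absence of absolutely continuous spectrum in Corollary~\ref{C1.4} was open for every $\gamma\le1/2$.

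The expectation that polynomial phases localize like random ones goes back at least to Griniasty--Fishman \cite{GF}. For the skew-shift at large coupling it was confirmed, for most parameters, by Bourgain--Goldstein--Schlag \cite{BGS}. At small coupling, Bourgain \cite{Bou1} found point spectrum for a set of frequencies that depends on $\lambda$. Kr\"uger obtained positive exponents at most energies when $d$ is large depending on $\lambda$ \cite{Kr1}, and near one energy for a special sampling function \cite{Kr2}. Han--Lemm--Schlag \cite{HLS} used Weyl sums to give evidence that $L_\lambda$ has order $\lambda^2$.

The paper of Lukic \cite{Luk} records a question of Last, asking how fast $f$ must decay, for a given class of $W$, to exclude singular continuous spectrum, and it treats finite sums of linear phases. Lukic expands the increments of the logarithm of the Pr\"ufer amplitude and sorts the terms by the power of the Pr\"ufer phase they carry. Oscillating terms cannot accumulate. The remaining terms are tested against the restrictions that the spectral measure puts on the growth of the amplitude, and there they must vanish.

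Our argument resembles this scheme, but now a positive term survives, and it is the absolutely continuous spectrum that must vanish. The summation by parts used in \cite{Luk} is not available, because our sequences resonate with every energy. Instead we expand over whole blocks and view the oscillating terms as functions of the energy. Where $f_n\approx\lambda$, their sum has frequencies near $\lambda^{-2}$. Different values of $\lambda$ therefore contribute like the terms of a lacunary series.

Section 2 treats the examples, and Section 3 sets up Pr\"ufer variables. Sections 4 and 5 contain the block expansion and the frequency estimates. The four theorems are proved in Sections 6--9.

\section{Square-Root Cancellation}

Here we verify the examples and show that Definition~\ref{D1.1} survives multiplication by an envelope. Let $\T=\mathbb R/2\pi\mathbb Z$ carry normalized Lebesgue measure, and let $\|\cdot\|_q$ be the norm of $L^q(\Omega\times\T)$. Put
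\[
\Psi_I(\theta)=\sum_{n\in I}W_ne^{in\theta},
\]
and let $\mathcal P$ be the projection onto frequencies $1\le|h|\le P$. By Parseval's identity, \eqref{1.4} says that
\begin{equation}\label{2.1}
\bigl\|\mathcal P|\Psi_I|^2\bigr\|_2^2\le2AP|I| .
\end{equation}

\begin{lemma}\label{L2.1}
The sequences {\rm (a)--(d)} have square-root cancellation. The constant $A$ does not depend on $\phi,\delta$ in {\rm (a)}, or on the $\delta_n$ in {\rm (c)}.
\end{lemma}

\begin{proof}
In \eqref{1.4} we may assume $P\le|I|$.

(a) By Hardy--Littlewood \cite{HL}, for badly approximable $\omega$,
\[
\Bigl|\sum_{n=1}^Ne^{2\pi i(\omega n^2+\phi n)}\Bigr|\le C_\omega N^{1/2}
\]
uniformly in $\phi$. The same bound follows on any interval of length $N$, and it also applies to $2\omega$. This gives \eqref{1.3}.

For $h\ge1$, the product $2W_nW_{n+h}$ is a sum of two cosines. One has a quadratic phase with leading coefficient $2\omega$, and the other has a linear phase with slope $2h\omega$. So the inner sum in \eqref{1.4} is $O(|I|^{1/2}+\operatorname{dist}(2h\omega,\mathbb Z)^{-1})$. The points $2h\omega$, $0\le h\le P$, are $c/P$-separated modulo $1$. Hence $\sum_{h=1}^P\operatorname{dist}(2h\omega,\mathbb Z)^{-2}\le CP^2$, and \eqref{1.4} follows.

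(b) The sequence is defined by $W_0=1$, $W_{2n}=W_n$, $W_{2n+1}=(-1)^nW_n$. For $\nu\ge1$, its generating polynomial on the block $[2^\nu l,2^\nu(l+1))$ is $W_lz^{2^\nu l}$ times one of two Shapiro polynomials, according to the parity of $l$. On the circle, the squared moduli of these two polynomials add up to $2^{\nu+1}$ \cite{Rud}. A dyadic decomposition gives $|\Psi_I|\le C|I|^{1/2}$, and so \eqref{1.3}.

Take $P<2^\nu\le2P$ and cut $I$ into such blocks and at most two end pieces. Only equal or adjacent pieces contribute to $\mathcal P|\Psi_I|^2$, and each contribution has norm $O(P)$. The diagonal contributions of two consecutive blocks cancel. The contribution of the pair $l,l+1$ is $e_l=W_lW_{l+1}$ times a function that depends only on the parity of $l$.

Now $e_{2l}=(-1)^l$ and $e_{2l+1}=(-1)^le_l$. Thus for each $v\ge0$ the numbers $e_{2^v(2l+1)-1}$ alternate in $l$. It follows that the sum of $e_l$ over the even, or the odd, points of an interval of length $N$ is $O(\log 2N)$. Therefore
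\[
\bigl\|\mathcal P|\Psi_I|^2\bigr\|_2\le CP\log(2|I|/P)\le C(P|I|)^{1/2}.
\]

(c) By strict convexity, the equations $n_1+n_2=n_3+n_4$ and $s_{n_1}+s_{n_2}=s_{n_3}+s_{n_4}$ force $\{n_1,n_2\}=\{n_3,n_4\}$. This gives the fourth moment bound. The sequences $2s_n$ and $s_{n+h}\pm s_n$, $h\ge1$, are strictly increasing in $n$. The other two bounds therefore follow from orthogonality in $\omega$.

(d) Every expectation in the definition involves at most four of the variables, so it has the same value as in the independent case.
\end{proof}

For a block $B=[a,a+m)$ of integers, define
\begin{equation}\label{2.2}
\Phi_B(k)=\sum_{n\in B}V_ne^{2ik(n-a)},\qquad v_h=\sum_{n:\ n,\,n+h\in B}V_nV_{n+h}.
\end{equation}

\begin{lemma}\label{L2.2}
If $f_a\le\lambda$, then with $C$ depending only on $A$,
\begin{gather}
\Bigl\|\sum_{n\in B}V_n\Bigr\|_4+\|\Phi_B\|_4\le C\lambda m^{1/2},\label{2.3}\\
\Bigl\|\sum_{n\in B}(V_n^2-\sigma^2f_n^2)\Bigr\|_2\le C\lambda^2m^{1/2},\label{2.4}\\
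\sum_{h=1}^P\E|v_h|^2\le C\lambda^4m\min(P,m).\label{2.5}
\end{gather}
\end{lemma}

\begin{proof}
Taking $P=|I|$ in \eqref{2.1} and adding the constant term gives $\|\Psi_I\|_4^4\le C|I|^2$. On $B$, the sequence $f$ is a combination of indicators of initial segments of $B$, with nonnegative coefficients of total $f_a$. The same holds for $f^2$, with total $f_a^2$. So \eqref{2.3} and \eqref{2.4} follow from the triangle inequality.

For \eqref{2.5} we may assume $P\le m$. By the same decomposition, it is enough to prove $\|\mathcal P(\Psi_I\overline{\Psi_{I'}})\|_2\le C(Pm)^{1/2}$ for initial segments $I\subset I'$. Write
\[
\Psi_I\overline{\Psi_{I'}}=|\Psi_I|^2+\Psi_I\overline{\Psi_{I'\setminus I}}.
\]
The first term is covered by \eqref{2.1}. The projection of the second is unchanged if we keep only the last $P$ sites of $I$ and the first $P$ sites of $I'\setminus I$. By the $L^4$ bound, its norm is at most $CP$.
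\end{proof}

\section{Pr\"ufer Variables}

This section introduces the Pr\"ufer variables, records how they depend on the energy, and relates them to $\mu_t$. Write $E=2\cos k$ with $0<k<\pi$, so that $\Gamma=\sigma^2/(8\sin^2k)$.

From now on, $K$ is a compact interval in the $k$ variable, $\|g\|_{q,K}=\|1_Kg\|_q$, and $\chi\in C_c^\infty(0,\pi)$. Products with $\chi$ are extended by zero to $\T$. Constants may depend on $A,\sigma,K,\chi,t$ and an upper bound for $f_1$.

Let $u$ be the solution with $u_1=1$ and $u_2=E-V_1-t$, and put $u_0=0$. The $u_n$ are the orthonormal polynomials of $\mu_t$, so
\begin{equation}\label{3.1}
\int u_n^2\,d\mu_t=1 .
\end{equation}
We take $t=0$ unless stated otherwise. Define
\begin{equation}\label{3.2}
y_n=e^{ik(n-1)}(u_n-e^{ik}u_{n-1}),\qquad r_n=|y_n|,\qquad b_n=e^{2ikn}\,\bar y_n/y_n .
\end{equation}
Then $r_n$ is the Pr\"ufer amplitude, and the unimodular number $b_n$ encodes the Pr\"ufer phase. On $K$, $r_n^2$ is comparable to $u_n^2+u_{n-1}^2$.

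For $n\ge2$ we have $y_{n+1}=y_n-V_nu_ne^{ikn}$ and $\Im(e^{-ikn}y_n)=-u_n\sin k$. Hence
\begin{equation}\label{3.3}
y_{n+1}=(1+N_n)y_n,\qquad N_ny=-iU_n(y-e^{2ikn}\bar y),\qquad U_n=\frac{V_n}{2\sin k}.
\end{equation}
The same formulas apply to any real solution. The maps $1+N_n$ are real-linear on $\mathbb C$ and have determinant $1$. For an interval $I$, let $T_I$ be their product over $n\in I$, with larger $n$ on the left. Then $\|T_I^{-1}\|=\|T_I\|$. All intervals below lie in $\{2,3,\dots\}$.

\begin{lemma}\label{L3.1}
The following hold for all $n\ge2$, uniformly on $\Omega$.
\begin{enumerate}[\rm (i)]
\item For $d\in\{0,1,2\}$ and $p\ge1$, $\bigl|\int\chi b_n^de^{ipk}\,dk\bigr|\le Cp^{-2}$.
\item The function $\chi b_n$ has total variation at most $Cn$.
\item The function $g=\chi\log r_n$ obeys
\[
\int_\T|g(k+s)-g(k)|\,dk\le Cn|s|\log(4\pi/|s|),\qquad 0<|s|\le\pi.
\]
\end{enumerate}
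\end{lemma}

\begin{proof}
(i) With $w_n=u_n/u_{n-1}$,
\[
b_n=e^{2ik}\Bigl(1+\frac{2i\sin k}{w_n-e^{ik}}\Bigr).
\]
Let $\Re k\in\operatorname{supp}\chi$ and $0<\Im k\le1$. Then $\Im E<0$, so $\Im w_2<0$. The recursion $w_{n+1}=E-V_n-1/w_n$ gives $\Im w_n<0$ for all $n\ge2$. Since $\Im e^{ik}\ge c>0$, the function $b_n$ extends analytically to this region, with a bound independent of $n$.

Put $\tilde\chi(x+i\tau)=(\chi(x)+i\tau\chi'(x))\rho(\tau)$, where $\rho$ is smooth, equals $1$ near $0$, and vanishes for $\tau\ge1$. Then $|\bar\partial\tilde\chi|\le C\tau$. Stokes' theorem bounds the integral by $C\int_0^1\tau e^{-p\tau}d\tau\le Cp^{-2}$.

(ii) The function $y_n$ is a nonzero polynomial in $z=e^{ik}$ of degree at most $2n$. So $b_n$ is a rational function of degree at most $2n$. Unless it is constant, it takes each value at most $2n$ times. Its total variation on the circle is thus at most $4\pi n$.

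(iii) On the circle, $\log|y_n|$ is a constant plus at most $2n$ terms $\log|1-wz|$ with $|w|\le1$. Each term has $L^1$ norm $O(1)$ and $L^1$ modulus of continuity $O(|s|\log(4\pi/|s|))$. For $|w|=1$ this is a direct computation, and for $|w|<1$ it follows by convolution with a Poisson kernel. The constant is $O(n)$, because $|\log r_n|\le Cn$ on $K$ by \eqref{3.3}. Multiplying by $\chi$ gives the claim.
\end{proof}

The next lemma is the link between $r_n$ and the spectral measures.

\begin{lemma}\label{L3.2}
\begin{enumerate}[\rm (i)]
\item For every realization of $W$ and a.e.\ $k$, $r_n\ge1/n$ for all large $n$.
\item Let $f_n\to0$ and $M_J\to\infty$. If $M_J^{-1}\log r_{2^J}\to\Gamma$ weakly in $L^{4/3}(\Omega\times K)$ for every $K$, then almost surely $\sigma_{\rm ac}(H_t)=\emptyset$ for all $t$.
\item Fix $V$, and suppose that for each $E$ in a set of full measure in $(-2,2)$ there is a nonzero solution $\psi(E)$ tending to $0$. Then for a.e.\ $t$, $\mu_t$-a.e.\ $E\in(-2,2)$ lies in that set, and $u(E)$ is a multiple of $\psi(E)$.
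\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $n\ge2$, $\pi^{-1}(u_n^2+u_{n-1}^2)^{-1}dE$ is a probability measure on $\mathbb R$ (Carmona's formula; see \cite{Sim2}). So $|\{k\in K:r_n<1/n\}|\le Cn^{-2}$, and the Borel--Cantelli lemma applies.

(ii) Let $w$ be the density, in the variable $k$, of the absolutely continuous part of $\mu_0$. For $\delta>0$, let $Z\subset\Omega\times K$ be the set where $w\ge\delta$. By \eqref{3.1},
\[
\int_Z\log r_n\le\int_Zr_n^2\le C/\delta.
\]
Hence $\int_Z\Gamma\le0$, and $Z$ is null. So $\mu_0$ is almost surely singular on $(-2,2)$. The spectrum outside $[-2,2]$ is discrete, and rank one perturbations preserve the absolutely continuous spectrum.

(iii) By spectral averaging \cite{SW}, $\int\mu_t\,dt$ is Lebesgue measure. So for a.e.\ $t$ the exceptional energies are $\mu_t$-null. By \eqref{3.1} and Fatou's lemma, $\liminf(u_n^2+u_{n+1}^2)<\infty$ for $\mu_t$-a.e.\ $E$. At such energies the Wronskian of $u$ and $\psi$, which is constant in $n$, must be $0$.
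\end{proof}

\section{Expansion on a Block}

We now expand $T_B$ to second order. The error has to be controlled by sums that have cancellation, since $\sum_B|V_n|$ will be large. Lemma~\ref{L4.1} is a dyadic version of the basic estimate of Lyons' rough path theory \cite{Lyo}. Related estimates for matrix products appear in \cite{OSTTW}.

Define
\[
S^1_B=\sum_{n\in B}N_n,\qquad S_B^2=\sum_{l,n\in B,\ l<n}N_nN_l,\qquad s_B=\|S_B^1\|+\|S_B^2\|^{1/2}.
\]
If $|B|\ge2$, split $B$ into a left part $B'$ and a right part $B''$ whose lengths differ by at most $1$. Put $R_B=s_B^3$ for singletons, and otherwise
\begin{equation}\label{4.1}
R_B=s_B^3+\tfrac65(R_{B'}+R_{B''}).
\end{equation}

\begin{lemma}\label{L4.1}
With absolute constants:
\begin{enumerate}[\rm (i)]
\item $\log\|T_I\|\le C(1+R_B)$ for every initial segment $I$ of $B$;
\item for $y\ne0$ and $w_i=(S^i_By)/y$,
\[
\log\frac{|T_By|}{|y|}=\Re\bigl(w_1+w_2-\tfrac12w_1^2\bigr)+O(R_B).
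\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q_B=1+S^1_B+S^2_B$ and $e_B=\|T_B-Q_B\|$. We first show that, for a small absolute constant $\epsilon_0$,
\begin{equation}\label{4.2}
R_B\le\epsilon_0\implies e_B\le30R_B .
\end{equation}
For singletons $e_B=0$. Otherwise $S^2_B=S^2_{B'}+S^2_{B''}+S^1_{B''}S^1_{B'}$, so
\[
Q_{B''}Q_{B'}-Q_B=S^1_{B''}S^2_{B'}+S^2_{B''}S^1_{B'}+S^2_{B''}S^2_{B'}.
\]
This has norm at most $3(R_{B'}+R_{B''})$. By induction on $|B|$,
\begin{align*}
e_B&\le e_{B''}(1+2s_{B'}+e_{B'})+e_{B'}(1+2s_{B''})+3(R_{B'}+R_{B''})\\
&\le\bigl(30(1+2\epsilon_0^{1/3}+30\epsilon_0)+3\bigr)(R_{B'}+R_{B''}).
\end{align*}
For small $\epsilon_0$ the prefactor is at most $36$, which proves \eqref{4.2}. In this case Taylor's formula gives (ii), and $\log\|T_B\|\le3R_B^{1/3}\le1$.

Next we show that
\begin{equation}\label{4.3}
R_B>\epsilon_0\implies\log\|T_B\|\le C_1R_B,\qquad C_1=12/\epsilon_0 .
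\end{equation}
For singletons, $\log\|T_B\|\le R_B^{1/3}\le C_1R_B$. Otherwise, induction and the previous case give
\[
\log\|T_B\|\le2+C_1(R_{B'}+R_{B''})\le2+\tfrac56C_1R_B\le C_1R_B.
\]
When $R_B>\epsilon_0$ we also have $s_B+s_B^2\le CR_B$. Then every term in (ii) is $O(R_B)$, so (ii) holds in all cases.

Finally, an initial segment of $B$ is a union of blocks obtained by repeated splitting, with at most one block at each depth $\nu$. Such a block has $R\le(5/6)^\nu R_B$. Summing the bound $\log\|T\|\le C(R^{1/3}+R)$ over $\nu$ gives (i).
\end{proof}

For $B=[a,a+m)$, we supplement \eqref{2.2} with
\[
\Phi_B^{(0)}=\sum_{h\ge1}v_he^{2ikh},\qquad
\Phi_B^{(1)}=\sum_{n\in B}V_n\Bigl(V_n+2\sum_{a\le l<n}V_l\Bigr)e^{2ik(n-a)} .
\]

\begin{lemma}\label{L4.2}
We have
\begin{multline}\label{4.4}
\log\frac{r_{a+m}}{r_a}=\frac{\sum_{n\in B}V_n^2}{8\sin^2k}+\Re\frac{i\Phi_Bb_a}{2\sin k}\\
+\Re\frac{2\Phi_B^{(0)}-2\Phi_B^{(1)}b_a+\Phi_B^2b_a^2}{8\sin^2k}+O(R_B).
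\end{multline}
If $f_a\le\lambda$, then
\begin{equation}\label{4.5}
\|s_B\|_{4,K}\le C\lambda m^{1/2},\qquad\|R_B\|_{4/3,K}\le C\lambda^3m^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
With all indices in $B$, let $D=\sum U_n$, $X=i\sum U_ne^{2ikn}$, and
\[
Y=\sum_{l<n}U_nU_le^{2ik(n-l)},\qquad Z=\sum_{l<n}U_nU_l(e^{2ikl}-e^{2ikn}).
\]
From \eqref{3.3},
\[
S^1_By=-iDy+X\bar y,\qquad S^2_By=\Bigl(Y-\tfrac12D^2+\tfrac12\sum U_n^2\Bigr)y+Z\bar y .
\]
Take $y=y_a$ and $\zeta=\bar y_a/y_a=e^{-2ika}b_a$. Then
\[
\Re\bigl(w_1+w_2-\tfrac12w_1^2\bigr)=\tfrac12\sum U_n^2+\Re\bigl(X\zeta+Y+(Z+iDX)\zeta-\tfrac12X^2\zeta^2\bigr).
\]
Since $Z+iDX=-e^{2ika}\Phi^{(1)}_B/(4\sin^2k)$, this is \eqref{4.4}.

By \eqref{2.3}, each Fourier coefficient of $\Phi_B^{(1)}$ has $L^2(\Omega)$ norm at most $C\lambda^2m^{1/2}$. Together with \eqref{2.5}, this gives $\|\Phi_B^{(0)}\|_2+\|\Phi_B^{(1)}\|_2\le C\lambda^2m$. On $K$,
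\[
s_B^2\le C\Bigl(\Bigl|\sum V_n\Bigr|^2+|\Phi_B|^2+\sum V_n^2+|\Phi_B^{(0)}|+|\Phi_B^{(1)}|\Bigr),
\]
and the first bound in \eqref{4.5} follows.

At depth $\nu$ of the splitting there are at most $2^\nu$ blocks, each of length at most $3m2^{-\nu}$. Hence
\[
\|R_B\|_{4/3,K}\le C\sum_{\nu\ge0}(\tfrac65)^\nu2^\nu(\lambda^2m2^{-\nu})^{3/2},
\]
and the series converges because $6/5<\sqrt2$.
\end{proof}

\section{Separating the Scales}

For $I=[a,b)$, define the deviation of the growth from its expected size,
\[
\Delta_I=\log\frac{r_b}{r_a}-\Gamma\sum_{n\in I}f_n^2 .
\]
We show that if $f\approx\lambda$ on $I$, then $\Delta_I$ is essentially made of frequencies near $\lambda^{-2}$. We then deduce a law of large numbers.

Let $\Pi_P$ be the projection onto all frequencies $p\le P$ in $k$, including the negative ones. Let $\F_P$ be the Fej\'er mean, with multiplier $(1-|p|/P)_+$. The first lemma says that multiplication by the Pr\"ufer phase moves little mass to lower frequencies. This is our substitute for independence.

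\begin{lemma}\label{L5.1}
Let $\Phi$ be a trigonometric polynomial with random coefficients, such that $\|\Pi_P\Phi\|_2\le\kappa P^{1/2}$ for all $P\ge1$. Then for $d\in\{0,1,2\}$ and all $n\ge2$, $P\ge1$,
\[
\|\Pi_P(\chi b_n^d\Phi)\|_2\le C\kappa P^{1/2}.
\]
\end{lemma}

\begin{proof}
Write $\Phi=\Pi_{2P}\Phi+\sum_{\nu\ge1}(\Pi_{2^{\nu+1}P}-\Pi_{2^\nu P})\Phi$. The first term contributes $C\kappa P^{1/2}$, since $\chi b_n^d$ is bounded. For the $\nu$th term, only frequencies of $\chi b_n^d$ below $-2^{\nu-1}$ matter. By Lemma~\ref{L3.1}(i), that part of $\chi b_n^d$ is at most $C2^{-\nu}$ in absolute value, uniformly on $\Omega$. So the $\nu$th term contributes at most $C2^{-\nu/2}\kappa P^{1/2}$.
\end{proof}

\begin{lemma}\label{L5.2}
Let $I=[a,b)$ and $f_a\le\lambda\le1$, and let $\chi$ be real.
\begin{enumerate}[\rm (i)]
\item $\bigl\|\max_{a\le n\le b}\log\|T_{[a,n)}\|\bigr\|_{4/3,K}\le C(1+\lambda^2|I|)$.
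\item If $P\ge1$ and $\delta=\lambda^2P\le1$, then $\|\F_P(\chi\Delta_I)\|_1\le C(\lambda^2|I|\delta^{1/6}+\delta^{1/2})$.
\item For $P\ge1$, $\|(1-\F_P)(\chi\Delta_I)\|_1\le Cb\log^2(2P)/P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Cut $I$ into at most $1+\lambda^2|I|$ blocks of length at most $\lceil\lambda^{-2}\rceil$. Apply Lemma~\ref{L4.1}(i) and \eqref{4.5} to each.

(ii) Let $m=\lceil\lambda^{-2}\delta^{1/3}\rceil$. Since $\lambda^{-2}\delta^{1/3}\ge P\ge1$, we have $\lambda^2m\le2\delta^{1/3}\le2$. Let $B\subset I$ be a block of length at most $m$. We claim that each of
\[
\Phi_B,\qquad\Phi_B^{(0)},\qquad\Phi_B^{(1)},\qquad\Phi_B^2
\]
satisfies the hypothesis of Lemma~\ref{L5.1} with $\kappa=C\lambda$.

All four have only nonnegative frequencies. The coefficients of $\Phi_B$ and $\Phi_B^{(1)}$ have $L^2(\Omega)$ norm at most $C\lambda$. For $\Phi_B^{(0)}$ we use \eqref{2.5}. For the square, note that for any $P'\ge1$, $\Pi_{P'}\Phi_B$ is the polynomial \eqref{2.2} of an initial segment of length at most $\min(m,2P')$. Hence
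\[
\|\Pi_{P'}(\Phi_B^2)\|_2\le\|\Pi_{P'}\Phi_B\|_4^2\le C\lambda^2(mP')^{1/2}\le C\lambda P'^{1/2}.
\]
This proves the claim.

Now apply Lemma~\ref{L5.1} to the terms of \eqref{4.4}, absorbing the powers of $\sin k$ into $\chi$. Use $\|\F_P\Re g\|_1\le\|\Pi_Pg\|_2$, and use \eqref{2.4} for the first term and \eqref{4.5} for the error. We obtain
\[
\|\F_P(\chi\Delta_B)\|_1\le C(\lambda P^{1/2}+\lambda^2m^{1/2}+\lambda^3m^{3/2})\le C\delta^{1/2}.
\]
Since $I$ is a union of at most $1+\lambda^2|I|\delta^{-1/3}$ such blocks, (ii) follows.

(iii) Integrate Lemma~\ref{L3.1}(iii), for $n=a$ and $n=b$, against the Fej\'er kernel, which is $O(\min(P,P^{-1}s^{-2}))$. The remaining term $\chi\Gamma\sum f_n^2$ has derivative $O(b)$ and obeys the same bound.
\end{proof}

\begin{lemma}\label{L5.3}
Let $G_j\in L^{4/3}(\Omega\times\T)$. Suppose that, for all large $j$, $\|G_j\|_{4/3}\le C$ and
\begin{align*}
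\|\F_PG_j\|_1&\le C(4^{-j}P)^{1/6}&&(1\le P\le4^j),\\
\|(1-\F_P)G_j\|_1&\le C4^j\log^2(2P)/P&&(P\ge1).
\end{align*}
Then $\frac1J\sum_{j\le J}G_j\to0$ almost everywhere.
\end{lemma}

\begin{proof}
We may discard finitely many $j$. Let $P_j=\lceil4^jj^{-6}\rceil$, $P_j'=4^jj^3$, and
\[
\tilde G_j=\F_{P'_j}(1-2\F_{2P_j}+\F_{P_j})G_j .
\]
Then $\|\tilde G_j\|_{4/3}\le C$ and $\|G_j-\tilde G_j\|_1\le C/j$. So $\sum_j|G_j-\tilde G_j|/j<\infty$ a.e. By Kronecker's lemma, it suffices to treat $\tilde G_j$.

The frequencies of $\tilde G_j$ lie in $P_j<|p|<P_j'$. Split $\{j\le J\}$ into residue classes modulo $\lceil5\log_2J\rceil+1$. Within one class, no dyadic range of $|p|$ meets the frequencies of two different $\tilde G_j$. By the Marcinkiewicz multiplier theorem \cite[Ch.~XV]{Zyg}, changing the signs of the terms in a class changes the $L^{4/3}$ norm of their sum by a bounded factor. Averaging over signs, we get for each class
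\[
\Bigl\|\sum\tilde G_j\Bigr\|_{4/3}\le C\Bigl\|\Bigl(\sum|\tilde G_j|^2\Bigr)^{1/2}\Bigr\|_{4/3}\le C\Bigl(\sum\|\tilde G_j\|_{4/3}^{4/3}\Bigr)^{3/4}.
\]
Thus $\|\sum_{j\le J}\tilde G_j\|_{4/3}\le CJ^{3/4}\log2J$. Consequently
\[
l^{-4}\Bigl(\Bigl|\sum_{j\le l^4}\tilde G_j\Bigr|+\sum_{l^4<j\le(l+1)^4}|\tilde G_j|\Bigr)
\]
has $L^{4/3}$ norm $O(l^{-1}\log2l)$. The $4/3$ powers of these norms are summable, so the expression tends to $0$ a.e.\ as $l\to\infty$. This proves the lemma.
\end{proof}

\section{Proof of the $\ell^2$ Dichotomy}

We prove Theorem~\ref{T1.1} by checking the hypothesis of Lemma~\ref{L3.2}(ii) with $M_J=\sum_{n<2^J}f_n^2\to\infty$. Let
\[
B_j=[2^j,2^{j+1}),\qquad\lambda_j=f_{2^j},\qquad\epsilon_j^2=2^j\lambda_j^2.
\]
We consider only $j\ge1$ with $\lambda_j\le1$, since the other blocks contribute $O(1)$ to $\log r_{2^J}$ on $K$. By monotonicity, $\sum_{j<J}\epsilon_j^2\le2M_J$.

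Lemma~\ref{L5.2}(ii) with $P=1$ gives
\begin{equation}\label{6.1}
\E\Bigl|\int\chi\,(\log r_{2^J}-\Gamma M_J)\,dk\Bigr|\le C+C\sum_{j<J}(\epsilon_j^2\lambda_j^{1/3}+\lambda_j)=o(M_J).
\end{equation}
Here we used $\lambda_j\to0$ and $\sum_{j<J}\lambda_j=\sum_{j<J}2^{-j/2}\epsilon_j\le CM_J^{1/2}$. Products of bounded functions on $\Omega$ with smooth functions supported in $K$ span a dense subspace of $L^4(\Omega\times K)$. It therefore remains to prove, for every real $\chi$, that
\begin{equation}\label{6.2}
\|\chi\log r_{2^J}\|_{4/3}\le C(1+M_J).
\end{equation}

A block with $\epsilon_j>1$ contributes $O(\epsilon_j^2)$, by Lemma~\ref{L5.2}(i). If $\epsilon_j\le1$, Lemmas~\ref{L4.1} and \ref{L4.2} give
\[
\Bigl\|\chi\log\frac{r_{2^{j+1}}}{r_{2^j}}-\Re g_j\Bigr\|_{4/3}\le C\epsilon_j^2,\qquad g_j=\frac{i\chi}{2\sin k}\,b_{2^j}\Phi_{B_j}.
\]
We show that the $g_j$ are almost orthogonal. We have $\|g_j\|_2\le C\epsilon_j$, and Lemma~\ref{L5.1} gives
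\begin{equation}\label{6.3}
\|\Pi_Pg_j\|_2\le C\epsilon_j(2^{-j}P)^{1/2}.
\end{equation}

Let $|s|\le2^{-j}$. Translation by $s$ changes $\Phi_{B_j}$ by at most $C\epsilon_j2^j|s|$ in $L^2$. By Lemma~\ref{L3.1}(ii), it changes the bounded function $\chi b_{2^j}/\sin k$ by at most $C(2^j|s|)^{1/4}$ in $L^4$. Since $\|\Phi_{B_j}\|_4\le C\epsilon_j$, it changes $g_j$ by at most $C\epsilon_j(2^j|s|)^{1/4}$ in $L^2$. Averaging the square of this bound over $|s|\le1/P$ and using Parseval's identity, we get
\begin{equation}\label{6.4}
\|(1-\Pi_P)g_j\|_2\le C\epsilon_j(2^j/P)^{1/4},\qquad P\ge2^j.
\end{equation}

For $l<j$, take $P=\lceil2^{(l+j)/2}\rceil$, and apply \eqref{6.3} to $g_j$ and \eqref{6.4} to $g_l$. This gives
\[
|\langle g_l,g_j\rangle|\le C\epsilon_l\epsilon_j2^{-(j-l)/8}.
\]
By Schur's test, $\|\sum g_j\|_2^2\le C\sum\epsilon_j^2\le CM_J$, where the sums run over $j<J$ with $\epsilon_j\le1$. This proves \eqref{6.2}, and with it Theorem~\ref{T1.1}.

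\section{Proof in the Slowly Decaying Case}

We now group the sites by the size of $f$. Let
\[
I_j=[n_j,n_{j+1}),\qquad m_j=\sum_{n\in I_j}f_n^2 .
\]
The following lemma will be used in the critical case as well. Sums over $j$ start at a fixed large index.

\begin{lemma}\label{L7.1}
Suppose that $f_n\to0$, and that $n_{j+1}\ge2n_j$ and $n_j\ge c4^j$ for large $j$, with $c>0$. Then for each fixed $t$, almost everywhere on $\Omega\times(0,\pi)$,
\begin{gather}
\frac1J\sum_{j<J}\frac1{m_j}\log\frac{r_{n_{j+1}}}{r_{n_j}}\to\Gamma,\label{7.1}\\
\max_{n_j\le n\le n_{j+1}}\log\|T_{[n_j,n)}\|=o(jm_j).\label{7.2}
\end{gather}
\end{lemma}

\begin{proof}
On $I_j$ we have $2^{-j-1}<f_n\le2^{-j}$, and $|I_j|\ge n_{j+1}/2$. So $m_j$, $4^{-j}|I_j|$ and $4^{-j}n_{j+1}$ are comparable and bounded below. Lemma~\ref{L5.2} with $\lambda=2^{-j}$ shows that $G_j=\chi\Delta_{I_j}/m_j$ satisfies the hypotheses of Lemma~\ref{L5.3}. This gives \eqref{7.1}.

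By Lemma~\ref{L5.2}(i), the left side of \eqref{7.2} divided by $jm_j$ has $L^{4/3}(\Omega\times K)$ norm $O(1/j)$. Since $\sum j^{-4/3}<\infty$, it tends to $0$ a.e.
\end{proof}

To prove Theorem~\ref{T1.2}, fix a realization of $W$ for which \eqref{7.1} and \eqref{7.2} hold with $t=0$ for a.e.\ $k$. We turn the growth of $u$ on some of the $I_j$ into decay of the Green function. This step is in the spirit of the barrier arguments in \cite{SS,KMP}.

Let $G(l,n)$ be the boundary value at $E+i0$ of $\langle\delta_l,(H_0-z)^{-1}\delta_n\rangle$. The latter is the Borel transform of a complex measure of total variation at most $1$. The weak type $(1,1)$ inequality for such transforms gives $|\{E:|G(l,n)|>\tau\}|\le C/\tau$. By the Borel--Cantelli lemma, for a.e.\ $E$ and all large $n$,
\[
\max_{l\le n}|G(l,n)|\le n^3.
\]
For a.e.\ $E$, the sequence $\psi_n=G(1,n)$ is a solution with $\psi_1\ne0$, and $G(l,n)=u_l\psi_n$ for $l\le n$. Since $r_l\le|u_l|+|u_{l-1}|$,
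\begin{equation}\label{7.3}
|\psi_n|\le2n^3/\max_{l\le n}r_l
\end{equation}
for large $n$.

Fix $0<\epsilon<1/2$. For large $n$, choose $J$ with $n_J\le n<n_{J+1}$. By \eqref{7.1}, the average of the summands over $(1-\epsilon)J\le j<J$ also tends to $\Gamma$. So for some $j$ in this range,
\[
\log r_{n_{j+1}}\ge\tfrac12\Gamma m_j+\log r_{n_j}\ge\tfrac12\Gamma m_j-\log n,
\]
where the last step uses Lemma~\ref{L3.2}(i). By \eqref{7.3},
\begin{equation}\label{7.4}
|\psi_n|\le2n^4\exp(-\tfrac12\Gamma m_j).
\end{equation}

For large $n$ we have $n<n_{2j}$ and $m_j\ge4^{-j-1}n_j$. Hence $m_j/\log n\to\infty$ by \eqref{1.5}, and $\psi$ decays faster than any power of $n$. By Lemma~\ref{L3.2}(iii), for a.e.\ $t$, $\mu_t$-a.e.\ $E\in(-2,2)$ is an eigenvalue of $H_t$ with eigenfunction $\psi(E)$. Every eigenvalue is an atom of $\mu_t$, so all eigenfunctions with eigenvalue in $(-2,2)$ are of this form. The rest of the spectrum is countable. This proves (i).

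For $f_n=\lambda n^{-\gamma}$, $n_j$ is comparable to $2^{j/\gamma}$ and $m_j$ to $n_j^{1-2\gamma}$. Since $\epsilon$ is arbitrary, \eqref{7.4} gives the upper bound in (ii). Summing \eqref{7.2} gives $\log\|T_{[2,n)}\|\le n^{1-2\gamma+o(1)}$ for a.e.\ $E$, which gives the lower bound. Theorem~\ref{T1.2} is proved.

\section{Proof in the Critical Case}

We use the deterministic form of Oseledets' theorem, due to Ruelle \cite{Rue}. Suppose that $A_j\in SL(2,\mathbb R)$, $\log\|A_j\|=o(j)$, and $j^{-1}\log\|A_j\cdots A_1\|\to\ell>0$. Then $j^{-1}\log|A_j\cdots A_1v|$ tends to $-\ell$ for the nonzero $v$ on one line, and to $\ell$ for all $v$ off that line.

Let $f_n=\lambda n^{-1/2}$. Then $n_j=\lceil\lambda^24^j\rceil$ and $m_j=\lambda^2\log4+O(4^{-j})$. By \eqref{7.2}, replacing $m_j$ by its limit in \eqref{7.1} changes the sum by a bounded amount. The sum then telescopes, and we get, almost everywhere,
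\[
\frac{\log r_{n_J}}{\log n_J}\to\lambda^2\Gamma=\frac\beta2 .
\]
This holds for both $t=0$ and $t=1$. The two corresponding solutions are linearly independent, so $\log\|T_{[2,n_J)}\|/\log n_J\to\beta/2$. Apply Ruelle's theorem to the maps $T_{I_j}$, and use \eqref{7.2} for the sites between consecutive $n_j$. This proves Theorem~\ref{T1.3}(i).

By Lemma~\ref{L3.2}(iii), for a.e.\ $t$ and $\mu_t$-a.e.\ $E\in(-2,2)$, $u$ is the decaying solution. It belongs to $\ell^2$ if $\beta>1$ and does not if $\beta<1$. Together with Theorem~\ref{T1.1}, this gives the spectral types in (ii).

For the dimension we use Jitomirskaya--Last \cite[Thm.~1.2]{JL}. Let $v$ be the solution with $v_1=0$ and $v_2=-1$, and write $\|u\|_L^2=\sum_{n\le L}u_n^2$. Their theorem states that, for $0<\alpha<1$,
\[
\limsup_{\epsilon\downarrow0}\frac{\mu_t((E-\epsilon,E+\epsilon))}{\epsilon^\alpha}=\infty
\iff\liminf_{L\to\infty}\frac{\|u\|_L}{\|v\|_L^{\alpha/(2-\alpha)}}=0 .
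\]
If $\beta<1$, then $\|u\|_L^2=L^{1-\beta+o(1)}$ and $\|v\|_L^2=L^{1+\beta+o(1)}$. The condition on the right therefore holds for $\alpha>1-\beta$ and fails for $\alpha<1-\beta$. This completes the proof of Theorem~\ref{T1.3}.

Corollary~\ref{C1.4} follows from Theorems~\ref{T1.1}--\ref{T1.3}, example (a), and \cite{DK}.

\section{Proof in the Constant Case}

Let $f_n\equiv\lambda\le1$. For each $k$, almost surely $n^{-1}\log\|T_{[2,n)}\|\to L_\lambda$. If $L_\lambda=0$, then $n^{-1}\log r_n\to0$. If $L_\lambda>0$, Ruelle's theorem shows that $n^{-1}\log r_n\to\pm L_\lambda$, and Lemma~\ref{L3.2}(i) excludes the minus sign almost everywhere. Since $|\log r_n|\le Cn$ on $K$, dominated convergence gives
\[
\frac{\chi\Delta_{[2,n)}}{\lambda^2n}\to G^\lambda:=\chi\,(\lambda^{-2}L_\lambda-\Gamma)\quad\text{in }L^{4/3}(\Omega\times\T).
\]
Passing to the limit in Lemma~\ref{L5.2}, we obtain, with $C$ independent of $\lambda$,
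\begin{align}
\|G^\lambda\|_{4/3}&\le C,\label{9.1}\\
\|\F_PG^\lambda\|_1&\le C(\lambda^2P)^{1/6}\qquad(1\le P\le\lambda^{-2}),\label{9.2}\\
\|(1-\F_P)G^\lambda\|_1&\le C\lambda^{-2}\log^2(2P)/P.\label{9.3}
\end{align}

The bounds \eqref{9.1} and \eqref{9.2}, with $P=1$ and arbitrary $\chi$, give Theorem~\ref{T1.5}(i). The change of variable from $k$ to $E$ is harmless on compact intervals.

Let $Z$ be the set in (ii). By H\"older's inequality and \eqref{9.1},
\[
\int_K\lambda^{-2}L_\lambda\,dE\le\frac12\int_K\Gamma\,dE+C|Z|^{1/4}.
\]
The left side tends to $\int_K\Gamma\,dE>0$, which proves (ii).

Finally, \eqref{9.1}--\eqref{9.3} show that $G_j=G^{\lambda_j}$ satisfies the hypotheses of Lemma~\ref{L5.3}. This proves (iii) and completes the proof of Theorem~\ref{T1.5}.

\end{document}
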